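\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\LARGE\bf Expanders Separate Convexity from SOS-Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $d$-th root of a convex form of degree $d$ is a seminorm. We show that in high dimension, convex forms and sos-convex forms give rise to different geometries. Our first result is that an sos-convex form satisfies a Poincar\'e inequality on every regular graph, with a constant that depends only on the degree of the form and the spectral gap of the graph. Our second and main result is an explicit construction, on every bounded-degree graph of large girth, of a convex quartic form that places adjacent vertices close together and distant vertices far apart. On expanders these forms violate the inequality by arbitrarily large factors.

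\noindent It follows that for every $d$ and $\kappa$ there is a convex quartic form whose norm is not within a factor $\kappa$ of the norm of any sos-convex form of degree at most $d$. This holds even if one may minimize over any number of auxiliary variables and change variables nonlinearly. It also follows that expanders embed coarsely into a Banach space whose norm is the fourth root of a polynomial.
\end{abstract}

\section{Introduction}

\subsection{Convexity and sos-convexity}

A polynomial is \emph{sos-convex} if its Hessian factors as $B(x)^TB(x)$ for a polynomial matrix $B$. Helton and Nie~\cite{HN} introduced this condition, which can be tested by semidefinite programming. Convexity itself is NP-hard to test already for quartics~\cite{AOPT}, so sos-convexity is the standard substitute when one has to search over convex polynomials.

Ahmadi and Parrilo~\cite{AP} determined when the substitution is exact. For forms in $n$ variables of degree $d$, this happens if and only if $n=2$, $d=2$ or $(n,d)=(3,4)$, the last case being joint work with Blekherman~\cite{ABP}. Later work has concentrated on whether convex forms are at least sums of squares. They are for quaternary quartics~\cite{EK} and ternary sextics~\cite{Sextic}. They are not in high dimension, as Blekherman~\cite{Ble} showed by a volume argument and Saunderson~\cite{Sau} by an example.

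These results concern exact membership in a cone, and they do not tell us whether the substitution loses any geometry. The counterexamples of~\cite{Ble,Sau}, for instance, are within a constant factor of a power of the Euclidean norm, which is sos-convex. In an application one would usually accept a constant factor, and one would also be willing to raise the degree or to add auxiliary variables. We ask whether sos-convex forms can imitate all convex forms once these freedoms are granted.

\subsection{Polynomial norms and expanders}

The question is naturally one about norms. The $d$-th root of a positive definite convex form of degree $d$ is called a \emph{polynomial norm}, and the design of such norms is one of the motivations in~\cite{AP}. Ahmadi, de Klerk and Hall~\cite{AdKH} showed that in a fixed dimension, sos-convex forms of growing degree approximate every norm. Our interest is in bounds that do not depend on the dimension.

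The tool we use is the Poincar\'e inequality on expander graphs. In a Hilbert space, a configuration of points indexed by an expander cannot have short edges and a large average distance. The same is true in $L_p$~\cite{Mat}, in Banach lattices of finite cotype, and in several other classes~\cite{Oz,Pis}. Whether it is true in every uniformly convex space was a well-known open problem; see~\cite{MN,ADTT}, and~\cite{KY,Laf} for the connection with the Novikov conjecture. The closest work to ours is the recent preprint~\cite{SR}. It uses expanders of large girth and a renorming of super weakly compact sets to construct a super-reflexive space whose unit sphere does not embed uniformly into Hilbert space.

Having a polynomial norm is far more restrictive than being uniformly convex. Among the spaces $\ell_p$, for example, only those with $p$ an even integer have an equivalent polynomial norm~\cite{HJ}. We nevertheless show that a polynomial of degree four suffices to contain expanders, while sos-convex forms of bounded degree never do.

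\subsection{Contributions and organization of the paper}

Section~\ref{sec:prelim} collects background material. In Section~\ref{sec:sos} we prove a dimension-free Poincar\'e inequality for sos-convex forms of every degree (Theorem~\ref{thm:poincare}), and extend it to their partial minimizations (Corollary~\ref{cor:quotient}). Section~\ref{sec:quartic} contains the main construction (Theorem~\ref{thm:quartic}), which attaches a convex quartic form to each bounded-degree graph of large girth. In Section~\ref{sec:gap} we combine the two results. Theorem~\ref{thm:gap} answers the question above in the negative, and Theorem~\ref{thm:banach} gives a Banach space with a quartic norm that contains expanders. Section~\ref{sec:concl} closes with some remarks and an open problem. None of the proofs relies on a computer.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background on convex forms}

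We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $H_g$ for the Hessian of $g$. Degrees $d$ are even and positive. A convex form $g$ of degree $d$ is nonnegative, and $g^{1/d}$ is a seminorm, namely the gauge of $\{g\le1\}$.

We use the polarization inequality in its usual form. If $P$ is a homogeneous polynomial map of degree $k$ with $|P(x)|\le\|x\|^k$ for some seminorm, then the associated symmetric $k$-linear map satisfies
\begin{equation}\label{eq:polar}
|P(x_1,\dots,x_k)|\le \frac{k^k}{k!}\,\|x_1\|\cdots\|x_k\|.
\end{equation}

Convex forms are uniformly convex, with a modulus that depends only on the degree.

\begin{lemma}\label{lem:uc}
There is $c_d>0$ such that every convex form $g$ of degree $d$ satisfies
\[
g\Big(\frac{x+y}{2}\Big)\le \frac{g(x)+g(y)}{2}-c_d\,g(x-y).
\]
\end{lemma}

\begin{proof}
Let $\phi(t)=g\big(\frac{x+y}{2}+t\,\frac{x-y}{2}\big)$. Since $\phi''\ge0$,
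\[
\tfrac12(\phi(1)+\phi(-1))-\phi(0)=\tfrac12\int_{-1}^1(1-|t|)\,|\phi''(t)|\,dt .
\]
The right side is the value at $\phi''$ of a norm on univariate polynomials of degree at most $d-2$. It therefore dominates a fixed multiple of the coefficient of $t^{d-2}$ in $\phi''$, which is $d(d-1)2^{-d}g(x-y)$.
\end{proof}

For a quartic form $F$ we abbreviate
\begin{equation}\label{eq:bracket}
[F](a,b):=\tfrac1{12}\,b^TH_F(a)\,b=\tfrac1{12}\big(F(a+b)+F(a-b)-2F(a)-2F(b)\big).
\end{equation}
Thus $F$ is convex if and only if $[F]\ge0$. If $Q,Q'$ are quadratic forms, with bilinear forms denoted by the same letters, then
\begin{equation}\label{eq:product}
[QQ'](a,b)=\tfrac16\big(Q(a)Q'(b)+Q(b)Q'(a)+4Q(a,b)Q'(a,b)\big).
\end{equation}
In particular, $[G^2](a,b)\ge\frac13G(a)G(b)$ for every quadratic form $G$.

\begin{lemma}\label{lem:perturb}
Let $G$ be a positive semidefinite quadratic form and $F$ a quartic form with $|F|\le\theta G^2$. Then $|[F](a,b)|\le2\theta\,G(a)G(b)$.
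\end{lemma}

\begin{proof}
By~\eqref{eq:bracket} and the parallelogram law, $|[F](a,b)|\le\frac\theta2(G(a)+G(b))^2$. Replace $(a,b)$ by $(ta,b/t)$, which leaves the left side unchanged, and take the infimum over $t>0$.
\end{proof}

\subsection{Background on expanders}

Graphs are finite, simple and connected, with vertex set $V$ and path metric $\dist$. We write $B(x,r)$ for the closed ball and $e_x$ for the standard basis vectors of $\R^V$. The \emph{girth} is the length of a shortest cycle.

The \emph{spectral gap} of a regular graph is $1-\lambda_2$, where $\lambda_2$ is the second largest eigenvalue of the normalized adjacency matrix. Lubotzky, Phillips and Sarnak~\cite{LPS} constructed a sequence of $6$-regular graphs with spectral gap at least $1-\sqrt5/3>1/4$ whose size and girth tend to infinity.

On a regular graph, let $u$ be a uniformly random vertex and $u'$ a uniformly random neighbor of $u$. If the spectral gap is at least $\gamma$, every function $h$ from $V$ to a Euclidean space satisfies $\E|h(u)-\E h|^2\le\frac1{2\gamma}\E|h(u)-h(u')|^2$. Variance is subadditive over independent coordinates. Hence, if $W$ is a Euclidean-valued function of independent uniform vertices $u_1,\dots,u_N$, then
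\begin{equation}\label{eq:tensor}
\E|W-\E W|^2\le\frac1{2\gamma}\sum_{l=1}^N\E|W-W^{(l)}|^2,
\end{equation}
where $W^{(l)}$ is obtained by replacing $u_l$ with a random neighbor.

For a function $g$ on $\R^n$ and points $z=(z_u)_{u\in V}$ in $\R^n$ with mean $\bar z$, we set
\[
\mathcal V_g(z)=\E\,g(z_u-\bar z),\qquad \mathcal E_g(z)=\E\,g(z_u-z_{u'}).
\]

A sequence of graphs \emph{embeds coarsely} into a normed space if there are maps of the graphs into the space with two properties. They have a common Lipschitz constant, and $\dist(x,y)\to\infty$ forces the distance between the images to tend to infinity, uniformly along the sequence.

\section{A Poincar\'e inequality for sos-convex forms}\label{sec:sos}

\begin{theorem}\label{thm:poincare}
For every even $d$ there is a constant $C_d$ with the following property. Let $g$ be an sos-convex form of degree $d$ in any number of variables, and let $z$ be a family of points indexed by a regular graph with spectral gap at least $\gamma$. Then
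\[
\mathcal V_g(z)\le(C_d/\gamma)^{d/2}\,\mathcal E_g(z).
\]
\end{theorem}

For $g(x)=\sum_ix_i^d$ an inequality of this kind is due to Matou\v sek~\cite{Mat}. A general sos-convex form has no preferred coordinates, so we work directly with the factorization of its Hessian. The following identity expresses the mean of a form through Hessian values that have a built-in antisymmetry.

\begin{lemma}\label{lem:identity}
Let $d=2k$. There are real numbers $c_{ij}$, $0\le i,j\le k$, depending only on $d$, with the following property. Let $g$ be any form of degree $d$, and let $X_1,X_2,\dots$ be independent copies of a finitely supported random vector $X$ of mean zero. For $s\in[0,1]$ put
\begin{gather*}
Y_{ij}(s)=s(X_1+\dots+X_{j+2})+(X_{j+3}+\dots+X_{i+j+2}),\\
\rho_{ij}(s)=\E\big[(X_1-X_2)^TH_g(Y_{ij}(s))(X_1-X_2)\big].
\end{gather*}
Then
\[
\E\,g(X)=\sum_{i,j}c_{ij}\int_0^1(1-s)\rho_{ij}(s)\,ds .
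\]
\end{lemma}

\begin{proof}
Both sides are linear in $g$, and powers of linear forms span the space of forms. We may therefore assume that $X$ is scalar and $g(x)=x^d/d!$, the coefficient of $t^d$ in $e^{tx}$. Let $M(t)=\E e^{tX}$ and $K=\log M$. Since $\E X=0$, both $M-1$ and $K$ are $O(t^2)$. We have
\[
\E\big[(X_1-X_2)^2e^{t(X_1+X_2)}\big]=2(M''M-M'^2)(t)=2K''(t)M(t)^2 .
\]
Hence $\rho_{ij}(s)$ is the coefficient of $t^d$ in
\[
2t^2K''(st)\,M(t)^i\,M(st)^{j+2}.
\]
Let $\sum c_{ij}\,p^iq^j$ be the Taylor polynomial of degree $k$ at $(p,q)=(1,1)$ of the analytic function $(p-1)/(2q^2\log p)$. At $p=M(t)$ and $q=M(st)$ the remainder is $O(t^{2k+2})$. So $\sum c_{ij}\rho_{ij}(s)$ is the coefficient of $t^d$ in
\[
t^2K''(st)\,\frac{e^{K(t)}-1}{K(t)} .
\]
Taylor's formula gives $\int_0^1(1-s)t^2K''(st)\,ds=K(t)$. The integral in the lemma is thus the coefficient of $t^d$ in $M(t)-1$, which is $\E\,g(X)$.
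\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Write $d=2k$, $\|x\|=g(x)^{1/d}$, $\mathcal V=\mathcal V_g(z)$ and $\mathcal E=\mathcal E_g(z)$. The letter $C$ denotes constants that depend only on $d$.

Let $H_g=B^TB$. The diagonal entries of $H_g$ are forms of degree $2k-2$, so the entries of $B$ are forms of degree $k-1$. Thus $\Psi(x,y)=B(x)y$ is a homogeneous polynomial map of degree $k$. Applying~\eqref{eq:polar} to $g$ gives
\[
|\Psi(x,y)|^2=y^TH_g(x)y\le C\,\|(x,y)\|^d,\qquad\text{where }\|(x,y)\|:=\|x\|+\|y\|.
\]
Applying~\eqref{eq:polar} to $\Psi$ then gives
\begin{equation}\label{eq:lip}
|\Psi(w)-\Psi(w')|\le C\,\|w-w'\|\,(\|w\|+\|w'\|)^{k-1}.
\end{equation}

Let $u_1,u_2,\dots$ be independent uniform vertices and $X_l=z_{u_l}-\bar z$. Fix $i,j,s$ as in Lemma~\ref{lem:identity}, and put
\[
W=\Psi\big(Y_{ij}(s),\,X_1-X_2\big),\qquad\text{so that}\qquad\rho_{ij}(s)=\E|W|^2 .
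\]
Exchanging $u_1$ and $u_2$ fixes $Y_{ij}(s)$ and changes the sign of $W$. Hence $\E W=0$, and~\eqref{eq:tensor} bounds $\rho_{ij}(s)$ itself.

The function $W$ depends on at most $d+2$ vertices. Replacing $u_l$ by a random neighbor $u_l'$ moves the argument of $\Psi$ by at most $2\|z_{u_l}-z_{u_l'}\|$. Before and after the replacement, the seminorm of this argument has $d$-th moment at most $C\mathcal V$. By~\eqref{eq:tensor}, \eqref{eq:lip} and H\"older's inequality,
\[
0\le\rho_{ij}(s)\le\frac C\gamma\,\mathcal E^{2/d}\,\mathcal V^{1-2/d}.
\]
Lemma~\ref{lem:identity} now yields $\mathcal V\le(C/\gamma)\,\mathcal E^{2/d}\mathcal V^{1-2/d}$, which is the claim.
\end{proof}

The inequality survives the elimination of auxiliary variables. If $g(x,w)$ is a convex form of degree $d$, we write
\[
\bar g(x)=\inf_w g(x,w).
\]
The function $\bar g$ is usually not a polynomial, but $\bar g^{1/d}$ is a seminorm, a quotient of $g^{1/d}$. To pass to quotients we convert the Poincar\'e inequality into a bound on a Markov operator, a device used in~\cite{MN,dLdS}.

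\begin{corollary}\label{cor:quotient}
There is a constant $K(d,\gamma)$ such that $\mathcal V_{\bar g}(x)\le K(d,\gamma)\,\mathcal E_{\bar g}(x)$ for every sos-convex form $g$ of degree $d$ and every family $x$ of points indexed by a regular graph with spectral gap at least $\gamma$.
\end{corollary}

\begin{proof}
Put $\|z\|_g=(\E\,g(z_u))^{1/d}$, and define $\|\cdot\|_{\bar g}$ in the same way. Let $(Pz)_u$ be the average of $\frac12(z_u+z_v)$ over the neighbors $v$ of $u$. The operator $P$ preserves means and does not increase either seminorm. If $z$ has mean zero, then Jensen's inequality, Lemma~\ref{lem:uc} and Theorem~\ref{thm:poincare} give
\[
\|Pz\|_g^d\le\|z\|_g^d-c_d\,\mathcal E_g(z)\le\big(1-c_d(\gamma/C_d)^{d/2}\big)\|z\|_g^d .
\]
So there is an integer $t=t(d,\gamma)$ such that $\|P^tz\|_g\le\frac14\|z\|_g$ for all $z$ of mean zero.

We may assume that $x$ has mean zero. For any family $w$, let $z$ be the family $(x_u,w_u)$ minus its mean. The first component of $z$ is $x$, and $\|z\|_g\le2\|(x,w)\|_g$. Hence $\|P^tx\|_{\bar g}\le\|P^tz\|_g\le\frac12\|(x,w)\|_g$. Taking the infimum over $w$ gives $\|P^tx\|_{\bar g}\le\frac12\|x\|_{\bar g}$, and therefore
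\[
\|x\|_{\bar g}\le2\|x-P^tx\|_{\bar g}\le2t\,\|x-Px\|_{\bar g}\le t\,\mathcal E_{\bar g}(x)^{1/d}.\qedhere
\]
\end{proof}

\section{Convex quartic forms on graphs of large girth}\label{sec:quartic}

We now show that convexity alone implies no such inequality, even in degree four.

\begin{theorem}\label{thm:quartic}
Let $D\ge2$ and $0<\eps<1/2$. There are integers $R$ and $L$ with the following property. For every graph of maximum degree at most $D$ and girth greater than $L$, there is a quartic form $F$ on $\R^V$, with positive definite Hessian away from the origin, such that
\begin{itemize}
\item[\textbf{(a)}] $F(e_x)\le2$ for every vertex $x$;
\item[\textbf{(b)}] $F(e_x-e_y)\le21\eps^2$ whenever $x$ and $y$ are adjacent;
\item[\textbf{(c)}] $F(e_x-e_y)\ge1$ whenever $\dist(x,y)>2R$.
\end{itemize}
\end{theorem}

The form is a weighted sum of terms $\Theta_{xy}$ indexed by pairs of vertices, plus a small multiple of $|a|^4$. We define these terms in Subsection~\ref{subsec:terms}. In Subsection~\ref{subsec:tree} we show that their sum over any tree-like ball is close to the square of a positive semidefinite quadratic form, and is therefore convex. In Subsection~\ref{subsec:glue} we pass from balls to the whole graph.

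\subsection{The local terms}\label{subsec:terms}

We begin with a nilpotent contraction that is almost symmetric and almost fixes a vector. Its existence reflects the unboundedness of triangular truncation~\cite{KP}. Throughout, $\delta=\eps^2/1000$.

\begin{lemma}\label{lem:S}
There are an integer $R\ge2$, a real $R\times R$ matrix $S$ and a unit vector $\xi\in\R^R$ such that
\[
S^R=0,\qquad|S|\le1-\eps,\qquad|S-S^T|\le\delta,\qquad\ip{S\xi}{\xi}\ge1-2\eps .
\]
\end{lemma}

\begin{proof}
Let $A_{ij}=1/(i-j)$ for $i>j$ and $A_{ij}=0$ otherwise. Hilbert's inequality~\cite{HLP} gives $|A-A^T|\le\pi$, and testing on the all-ones vector gives $|A|\ge\log R-1$. Take $R$ so large that $|A|\ge\pi/\delta$, and put $S=(1-\eps)A/|A|$. The first three properties hold. The symmetric part of $S$ has norm at least $1-\eps-\delta/2$. Its entries are nonnegative, so its norm is an eigenvalue, and we let $\xi$ be a corresponding unit eigenvector.
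\end{proof}

Fix $R,S,\xi$. Let $J$ be a large integer, to be chosen in terms of $D$ and $\eps$ only, and put
\[
r_j=3^jR\quad(1\le j\le J),\qquad L=4r_J .
\]
Fix a graph as in the theorem. Two vertices at distance at most $2r_J$ are joined by a unique shortest path. Every ball of radius at most $r_J$ induces a tree, and the paths of this tree are shortest paths of the graph.

For a vertex $x$ and a neighbor $y$ of $x$, define the following $\R^R$-valued linear functions of $a\in\R^V$:
\[
\varphi_x=\sum_{w\in V}a_w\,S^{\dist(w,x)}\xi,\qquad
\beta_{xy}=\sum_{w:\ \dist(w,x)<\dist(w,y)}a_w\,S^{\dist(w,x)}\xi .
\]
With a scalar in place of $S$, such sums are familiar from the work of Pytlik and Szwarc~\cite{PS} on free groups. Here nilpotency makes them local: both depend only on the coordinates in $B(x,R-1)$.

A vertex at the same distance $k$ from $x$ and $y$ produces a cycle of length at most $2k+1$, and then $S^k=0$. Consequently
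\begin{equation}\label{eq:split}
\varphi_x=\beta_{xy}+S\beta_{yx}.
\end{equation}
We also put
\[
\nu_x=|\varphi_x|^2,\qquad q(\beta)=|\beta|^2-|S\beta|^2,
\]
and note that $\eps|\beta|^2\le q(\beta)\le|\beta|^2$.

For $\dist(x,y)\le2r_J$ we define a quartic form $\Theta_{xy}=\Theta_{yx}$ in $a$ as follows.
\begin{itemize}
\item If $x=y$, then $\Theta_{xx}=\nu_x^2$.
\item If $x$ and $y$ are adjacent, then with $u=\beta_{xy}$ and $v=\beta_{yx}$,
\[
2\Theta_{xy}=(|u|^2+|v|^2)^2+4|v|^2\ip{Su}{v}+4|u|^2\ip{u}{Sv}+4\ip{Su}{v}\ip{u}{Sv}-\nu_x^2-\nu_y^2 .
\]
\item If $\dist(x,y)\ge2$, then $\Theta_{xy}=q(\beta_{xx'})\,q(\beta_{yy'})$, where $x'$ and $y'$ are the neighbors of $x$ and $y$ on the shortest path between them.
\end{itemize}
The form of Theorem~\ref{thm:quartic} is
\begin{equation}\label{eq:F}
F(a)=\eps^2|a|^4+\frac1J\sum_{j=1}^JF_{r_j}(a),\qquad\text{where}\qquad F_r=\sum_{(x,y):\ \dist(x,y)\le r}\Theta_{xy}.
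\end{equation}
All sums over pairs of vertices are over ordered pairs.

The next lemma bounds the Hessian of each term. Its constant does not depend on $J$ or on the graph.

\begin{lemma}\label{lem:local}
There is $M=M(D,R)$ such that for any unit vectors $a,b\in\R^V$ there is a probability measure $\sigma$ on $V$ with
\[
|[\Theta_{xy}](a,b)|\le M\sigma(x)\sigma(y)\qquad\text{whenever }\dist(x,y)\le2r_J .
\]
\end{lemma}

\begin{proof}
Balls of radius $R$ have at most $N=D^{R+1}$ vertices. Put $\mu(x)=\sum_{w\in B(x,R)}(a_w^2+b_w^2)$, so that $0<\sum_x\mu(x)\le2N$.

Suppose that $\dist(x,y)\ge2$. Then $\Theta_{xy}=QQ'$, where $Q$ and $Q'$ are positive semidefinite. By Cauchy--Schwarz, $Q(a),Q(b)\le N\mu(x)$ and $Q'(a),Q'(b)\le N\mu(y)$. Now~\eqref{eq:product} gives $|[\Theta_{xy}](a,b)|\le N^2\mu(x)\mu(y)$.

Suppose that $\dist(x,y)\le1$, and let $G$ be the sum of the squares of the coordinates in $B(x,R)\cap B(y,R)$. Each vector $\varphi$ or $\beta$ that occurs in $\Theta_{xy}$ depends only on these coordinates and has squared length at most $NG$. Hence $|\Theta_{xy}|\le9N^2G^2$, and Lemma~\ref{lem:perturb} gives $|[\Theta_{xy}](a,b)|\le18N^2\mu(x)\mu(y)$.

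We take $\sigma$ proportional to $\mu$ and $M=72N^4$.
\end{proof}

\subsection{Convexity on a tree}\label{subsec:tree}

Let $C$ be a ball of radius at most $r_J$, and put $F^C=\sum_{x,y\in C}\Theta_{xy}$. Root the tree $C$ at any vertex $o\in C$, and let $x^+$ denote the parent of $x\ne o$. Define the positive semidefinite quadratic form
\[
G_o=\nu_o+\sum_{x\in C\setminus\{o\}}q(\beta_{xx^+}).
\]

\begin{lemma}\label{lem:tree}
We have $|F^C-G_o^2|\le\frac1{50}G_o^2$ on $\R^V$. In particular, $F^C$ is convex.
\end{lemma}

\begin{proof}
The second claim follows from the first, because Lemma~\ref{lem:perturb} then gives $[F^C](a,b)\ge(\frac13-\frac1{25})G_o(a)G_o(b)$.

To prove the first claim, we evaluate everything at a fixed $a$ and write $G=G_o$. Unless stated otherwise, sums run over $C\setminus\{o\}$. Put
\[
u_x=\beta_{xx^+},\qquad v_x=\beta_{x^+x},\qquad p_x=q(u_x),\qquad\bar p_x=q(v_x),
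\]
and let $m_x$ be the sum of $p_y$ over the strict descendants $y$ of $x$. By~\eqref{eq:split},
\begin{equation}\label{eq:edge}
\nu_{x^+}+p_x=|u_x|^2+|v_x|^2+2\ip{Su_x}{v_x},\qquad
\nu_x+\bar p_x=|u_x|^2+|v_x|^2+2\ip{u_x}{Sv_x}.
\end{equation}
The difference of these two quantities is
\[
\Delta_x:=(\nu_{x^+}+p_x)-(\nu_x+\bar p_x)=2\ip{(S-S^T)u_x}{v_x}.
\]

\emph{Step 1: an exact identity.} We claim that
\begin{equation}\label{eq:exact}
G^2-F^C=2\sum_x\Delta_x\big(|u_x|^2+\ip{Su_x}{v_x}+m_x\big).
\end{equation}
Let $\Phi$ be the sum of $\Theta_{xy}$ over the pairs in $C$ at distance at least two. Let $I$ be the sum of $p_xp_y$ over the ordered pairs of distinct vertices neither of which is an ancestor of the other. Such a pair has $\Theta_{xy}=p_xp_y$. In each remaining pair, one vertex $y$ is a strict descendant of a child $z$ of the other, and the term is $p_y\bar p_z$. Therefore
\[
\Phi=I+2\sum_z\bar p_zm_z .
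\]
On the other hand, squaring $G=\nu_o+\sum_xp_x$ gives
\[
G^2=\nu_o^2+2\nu_o\sum_xp_x+\sum_xp_x^2+I+2\sum_zp_zm_z .
\]
Now $p_z-\bar p_z=\nu_z-\nu_{z^+}+\Delta_z$. Telescoping over the strict ancestors $z\ne o$ of each vertex $x$, we get
\[
\sum_z(\nu_z-\nu_{z^+})m_z=\sum_xp_x(\nu_{x^+}-\nu_o).
\]
It follows that
\begin{equation}\label{eq:mid}
G^2-\Phi=\nu_o^2+\sum_x\big((\nu_{x^+}+p_x)^2-\nu_{x^+}^2\big)+2\sum_x\Delta_xm_x .
\end{equation}
Squaring the first identity in~\eqref{eq:edge} and comparing with the definition of $\Theta_{xx^+}$ gives
\[
(\nu_{x^+}+p_x)^2-\nu_{x^+}^2=2\Theta_{xx^+}+\nu_x^2+2\Delta_x\big(|u_x|^2+\ip{Su_x}{v_x}\big).
\]
Since $F^C=\nu_o^2+\sum_x(\nu_x^2+2\Theta_{xx^+})+\Phi$, substituting this into~\eqref{eq:mid} proves~\eqref{eq:exact}.

\emph{Step 2: changing the root.} Moving the root from $x$ to $x^+$ replaces $\nu_x+\bar p_x$ by $\nu_{x^+}+p_x$ and leaves the other terms unchanged. Thus $G_{x^+}-G_x=\Delta_x$. We also have
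\[
|\Delta_x|\le2\delta|u_x||v_x|\le(\delta/\eps)(p_x+\bar p_x).
\]
For $y\in C$, let $\pi(y)$ be the set of vertices other than $o$ on the path from $y$ to $o$. For $x\in\pi(y)$, the number $p_x$ is a term of $G$ and $\bar p_x$ is a term of $G_y$. Hence
\[
|G_y-G|\le\sum_{x\in\pi(y)}|\Delta_x|\le(\delta/\eps)(G+G_y).
\]
As $\delta/\eps\le1/3$, we conclude that for every $y\in C$,
\begin{equation}\label{eq:path}
G_y\le2G\qquad\text{and}\qquad\sum_{x\in\pi(y)}|\Delta_x|\le3\delta G/\eps .
\end{equation}

\emph{Step 3: the error terms.} We have $\sum_x|u_x|^2\le G/\eps$, and $|v_x|^2\le\bar p_x/\eps\le G_x/\eps\le2G/\eps$ for every $x$. Together with~\eqref{eq:path}, this gives
\begin{align*}
\sum_x|\Delta_x|\,|u_x|^2&\le3\delta G^2/\eps^2,\\
\sum_x|\Delta_x|\,|\ip{Su_x}{v_x}|&\le2\delta\sum_x|u_x|^2|v_x|^2\le4\delta G^2/\eps^2,\\
\sum_x|\Delta_x|\,m_x&\le\sum_yp_y\sum_{x\in\pi(y)}|\Delta_x|\le3\delta G^2/\eps .
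\end{align*}
By~\eqref{eq:exact}, $|G^2-F^C|\le20\,\delta G^2/\eps^2=G^2/50$.
\end{proof}

\subsection{Convexity on the whole graph}\label{subsec:glue}

We need not expect the individual forms $F_r$ to be convex. However, once $a$ and $b$ are fixed, at most scales $r$ the Hessian of $F_r$ is close to that of a sum of forms $F^C$ over disjoint balls. The balls come from the next lemma, a pigeonhole argument in the spirit of region growing~\cite{LR}.

\begin{lemma}\label{lem:cluster}
Let $\sigma$ be a probability measure on $V$, let $r\ge1$ and $0<\tau\le1$, and put
\[
\eta(r)=(\sigma\otimes\sigma)\{(x,y):r<\dist(x,y)\le3r\}.
\]
There is a family of pairwise disjoint balls $C_i$ of radius $r$ such that the symmetric difference $\Omega$ of $\{(x,y):\dist(x,y)\le r\}$ and $\bigcup_iC_i\times C_i$ satisfies
\[
(\sigma\otimes\sigma)(\Omega)\le3\tau+2\eta(r)/\tau^2 .
\]
\end{lemma}

\begin{proof}
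Let $A(x)=B(x,3r)\setminus B(x,r)$. Call $x$ \emph{good} if $\sigma(B(x,r))\ge\tau$ and $\sigma(A(x))\le\tau^2$. Choose a maximal, possibly empty, family of good points $z_i$ at mutual distances greater than $2r$, and put $C_i=B(z_i,r)$. These balls are disjoint, so there are at most $1/\tau$ of them.

A pair in $\Omega$ that lies in some $C_i\times C_i$ has $r<\dist(x,y)\le2r$. Such pairs have measure at most $\eta(r)$. Every other pair in $\Omega$ has $\dist(x,y)\le r$ and falls in one of three cases.
\begin{itemize}
\item $\sigma(B(x,r))<\tau$. These pairs have measure at most $\tau$.
\item $\sigma(A(x))>\tau^2$. By Markov's inequality, these pairs have measure at most $\eta(r)/\tau^2$.
\item $x$ is good. By maximality, $\dist(x,z_i)\le2r$ for some $i$, so $x$ and $y$ lie in $B(z_i,3r)$. They do not both lie in $C_i$, so one of them lies in $A(z_i)$. These pairs have measure at most $2\sum_i\sigma(A(z_i))\le2\tau$.
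\end{itemize}
Adding the four bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quartic}]
Let $M$ be the constant of Lemma~\ref{lem:local}. Choose $J$ so that $5MJ^{-1/3}\le\eps^2/6$, put $\tau=J^{-1/3}$, and let $F$ be given by~\eqref{eq:F}.

\emph{Convexity.} Fix unit vectors $a,b$, and let $\sigma$ be the measure of Lemma~\ref{lem:local}. For each $j$, apply Lemma~\ref{lem:cluster} with $r=r_j$. The forms $F_{r_j}$ and $\sum_iF^{C_i}$ differ by a signed sum of the terms $\Theta_{xy}$ with $(x,y)\in\Omega$, and each $F^{C_i}$ is convex by Lemma~\ref{lem:tree}. Hence
\[
[F_{r_j}](a,b)\ge-M\big(3\tau+2\eta(r_j)/\tau^2\big).
\]
The intervals $(r_j,3r_j]$ are disjoint, so $\sum_j\eta(r_j)\le1$. Averaging over $j$, we obtain
\[
[F](a,b)\ge\frac{\eps^2}{3}-M\Big(3\tau+\frac2{\tau^2J}\Big)=\frac{\eps^2}{3}-5MJ^{-1/3}\ge\frac{\eps^2}{6}.
\]
Thus the Hessian of $F$ is positive definite away from the origin.

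\emph{Properties \textbf{(a)} and \textbf{(b)}.} Let $a$ be supported in $B(x,1)$, and put $C=B(x,R+1)$. A term $\Theta_{zz'}(a)$ vanishes unless $z,z'\in C$, and $C$ has diameter at most $2R+2\le r_1$. Hence $F_{r_j}(a)=F^C(a)$ for every $j$. We root $C$ at $x$ and apply Lemma~\ref{lem:tree}.

For $a=e_x$, all the vectors $\beta_{zz^+}$ vanish and $G_x(a)=|\xi|^2=1$. Therefore
\begin{equation}\label{eq:point}
\tfrac{49}{50}\le F_{r_j}(e_x)\le\tfrac{51}{50},
\end{equation}
which gives \textbf{(a)}. For $a=e_x-e_y$ with $y$ adjacent to $x$, the only nonzero vector $\beta_{zz^+}$ is $\beta_{yx}=-\xi$. So
\[
G_x(a)=|\xi-S\xi|^2+q(\xi)=2-2\ip{S\xi}{\xi}\le4\eps .
\]
Thus $F(a)\le4\eps^2+\frac{51}{50}\cdot16\eps^2\le21\eps^2$, which is \textbf{(b)}.

\emph{Property \textbf{(c)}.} Let $\dist(x,y)>2R$. No ball of radius $R$ contains both $x$ and $y$. Hence each $\Theta_{zz'}$ with $\dist(z,z')\le1$, and each form $q(\beta_{zz'})$, depends on at most one of the coordinates $a_x,a_y$. Its value at $e_x-e_y$ is then the sum of its values at $e_x$ and $e_y$. Since $q\ge0$, it follows that
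\[
\Theta_{zz'}(e_x-e_y)\ge\Theta_{zz'}(e_x)+\Theta_{zz'}(e_y)
\]
for all pairs $z,z'$. By~\eqref{eq:point}, $F(e_x-e_y)\ge2\cdot\frac{49}{50}\ge1$.
\end{proof}

\section{The gap between convexity and sos-convexity in high dimension}\label{sec:gap}

We can now answer the question raised in the introduction.

\begin{theorem}\label{thm:gap}
For every $d_0$ and every $\kappa\ge1$ there are an integer $n$ and a positive definite convex quartic form $F$ in $n$ variables with the following property. No sos-convex form $g(x,w)$ of degree $d\le d_0$, with any number of auxiliary variables $w$, satisfies
\[
F(x)^{1/4}\le\inf_wg(x,w)^{1/d}\le\kappa\,F(x)^{1/4}\qquad\text{for all }x\in\R^n .
\]
More generally, there are no such form $g$, in any number of variables, and map $f$, linear or not, such that
\begin{equation}\label{eq:bilip}
F(x-y)^{1/4}\le\bar g\big(f(x)-f(y)\big)^{1/d}\le\kappa\,F(x-y)^{1/4}\qquad\text{for all }x,y\in\R^n .
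\end{equation}
\end{theorem}

\begin{proof}
It suffices to prove the second statement. Choose $\eps\in(0,1/2)$ so small that
\[
2^dK(d,\tfrac14)\,\kappa^d(21\eps^2)^{d/4}<\tfrac12\qquad\text{for every even }d\le d_0,
\]
where $K$ is the constant of Corollary~\ref{cor:quotient}. Let $R$ and $L$ be given by Theorem~\ref{thm:quartic} for $D=6$. Take a $6$-regular graph with spectral gap at least $1/4$, girth greater than $L$, and at least $2\cdot6^{2R+1}$ vertices. At least half of the pairs of its vertices are at distance greater than $2R$. Let $F$ be the form that Theorem~\ref{thm:quartic} attaches to this graph.

Suppose that~\eqref{eq:bilip} holds, and put $z_u=f(e_u)$. Let $u$ and $v$ be independent uniform vertices. We use, in this order, property \textbf{(c)}, the triangle inequality, Corollary~\ref{cor:quotient} and property \textbf{(b)}:
\[
\tfrac12\le\E\,\bar g(z_u-z_v)\le2^d\,\mathcal V_{\bar g}(z)\le2^dK(d,\tfrac14)\,\mathcal E_{\bar g}(z)\le2^dK(d,\tfrac14)\,\kappa^d(21\eps^2)^{d/4}.
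\]
This contradicts the choice of $\eps$.
\end{proof}

The forms for different values of $\eps$ can be assembled into a single space.

\begin{theorem}\label{thm:banach}
There is a separable Banach space $X$ such that $\|x\|^4$ is a continuous homogeneous polynomial of degree four on $X$, and such that every sequence of graphs of bounded degree whose size and girth tend to infinity embeds coarsely into $X$. In particular, the expanders of~\cite{LPS} embed coarsely into $X$.
\end{theorem}

\begin{proof}
For $k\ge2$, let $R_k$ and $L_k$ be given by Theorem~\ref{thm:quartic} with $D=k$ and $\eps=2^{-k}/5$. Call $k$ \emph{admissible} for a graph $\Gamma$ if $\Gamma$ has at least $k$ vertices, maximum degree at most $k$, and girth greater than $L_k$. Let $F_\Gamma$ be the sum of $\frac14|a|^4$ and of the forms given by Theorem~\ref{thm:quartic} for the finitely many admissible $k$. This is a positive definite convex quartic form.

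Let $X$ be the $\ell_4$-sum of the normed spaces $(\R^{V(\Gamma)},F_\Gamma^{1/4})$ over all isomorphism classes of graphs $\Gamma$. Then $\|x\|^4=\sum_\Gamma F_\Gamma(x_\Gamma)$. By~\eqref{eq:polar} and H\"older's inequality, this is the restriction to the diagonal of a bounded $4$-linear form.

Map each vertex $x$ of $\Gamma$ to $e_x$. For adjacent vertices, $F_\Gamma(e_x-e_y)\le1+\sum_k4^{-k}\le2$, so these maps have a common Lipschitz constant. Now take a sequence as in the theorem, with degrees at most $D$, where $D\ge2$, and fix $m$. The integers $D+1,\dots,D+m$ are admissible for all but finitely many graphs in the sequence. In these graphs, property \textbf{(c)} gives $F_\Gamma(e_x-e_y)\ge m$ as soon as $\dist(x,y)>2\max_{k\le D+m}R_k$. The finitely many exceptional graphs have bounded diameter. Hence the embedding is coarse.
\end{proof}

\begin{remark}{\bf Comparison with uniform convexity.}
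The norm of $X$ is real analytic away from the origin, and it is uniformly convex by Lemma~\ref{lem:uc}. By a theorem of Ozawa~\cite{Oz}, a Banach space whose unit ball embeds uniformly into Hilbert space does not coarsely contain expanders, so the unit ball of $X$ has no such embedding. Uniformly convex spaces with this kind of behavior are the subject of~\cite{SR}, and we do not claim their existence as new. What Theorem~\ref{thm:banach} adds is that the norm can be the root of a polynomial. The degree four is the smallest possible, since degree two gives a Hilbert space.
\end{remark}

\begin{remark}{\bf Why the convexity proof is not a sum of squares proof.}
The balls $C_i$ in the proof of Theorem~\ref{thm:quartic} depend on the point $a$ and the direction $b$ at which the Hessian is tested. A factorization $H_F=B^TB$ would instead represent all Hessian values in one Euclidean space, to which the spectral gap applies. Theorem~\ref{thm:poincare} shows that on an expander, for small $\eps$, no such common representation exists.
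\end{remark}

\section{Concluding remarks and an open problem}\label{sec:concl}

The classification of Ahmadi and Parrilo says in which dimensions and degrees some convex form fails to be sos-convex. Theorem~\ref{thm:gap} shows that in high dimension this failure cannot be repaired by accepting a constant factor, raising the degree by a bounded amount, or adding variables. The obstruction is geometric. Sos-convex forms inherit the Poincar\'e inequalities of Hilbert space on all expanders, whereas a convex quartic can be glued together from nearly Euclidean pieces that fit no global Euclidean structure. Our argument needs very many variables, and it does not bear on the smallest dimension in which a convex form can fail to be a sum of squares.

This suggests a quantitative problem. For fixed $d_0$, let $\kappa(n)$ be the best factor within which every quartic norm on $\R^n$ can be approximated by a partial minimization of an sos-convex form of degree at most $d_0$. John's theorem gives $\kappa(n)\le\sqrt n$, and Theorem~\ref{thm:gap} gives $\kappa(n)\to\infty$, but our construction yields only an extremely slow rate. \emph{Does $\kappa(n)$ grow like a power of $n$ for every fixed $d_0$?}

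\end{document}
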